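# The strength of a spherical design exceeds its degree by at most a logarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** Delsarte, Goethals and Seidel proved that a spherical $t$-design with $s$ distances satisfies $t\le 2s$. We prove $t\le s+O(\log s)$, uniformly in all dimensions $d\ge3$. We also show that sharp configurations have strength at most 11, the value attained by the Leech lattice, and we prove the Bannai–Kurihara–Nozaki conjecture on stiff configurations. The main tool is an asymptotically optimal bound for Jacobi quadrature formulas with nodes in a $p$-adic field.

## 1. Introduction

Throughout, $d\ge3$. A finite set $X\subset S^{d-1}$ is a *$t$-design* if every polynomial of degree at most $t$ has the same average on $X$ as on the sphere. Its *degree* $s\ge1$ is the number of inner products between distinct points. It is *sharp* if $t\ge 2s-1$. Sharp configurations attain the Levenshtein bound [L] and are universally optimal [CK]. A $(2m-1)$-design contained in $m$ parallel hyperplanes is *$m$-stiff*.

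### Previous results

Delsarte, Goethals and Seidel [DGS] proved $t\le2s$, with equality only for tight designs. Bannai and Damerell [BD] excluded $t=2s$ for $s\ge3$, and excluded antipodal designs with $t=2s-1$ for $s\ge7$. Bannai and Bannai [BB] raise the problem of showing that $t$ cannot be close to $2s$ when $t$ is large.

Boyvalenkov, Nozaki and Safaei [BNS] proved that if $t\ge2s-2$ and $s\ge3$, then all inner products are rational, except for the icosahedron. Absolute bounds on $t$ are known under additional hypotheses, for instance for $P$- and $Q$-polynomial schemes [LMMST]. To my knowledge, the best general bound has remained $t\le2s-1$ for $s\geq 3$, and the strength of sharp configurations was not known to be bounded.

Bannai, Kurihara and Nozaki [BKN] conjectured that no $m$-stiff configuration exists for $m\ge6$. They proved this for $6\le m\le10$, for $d\le120$, for odd $d\le1999$, and when one of $d,m$ is large in terms of the other.

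### New results

**Theorem 1.** Every $t$-design of degree $s$ in $S^{d-1}$, $d\ge3$, satisfies
$$t\le s+148\lfloor\log_3(2s+2)\rfloor .$$
If its inner products are rational, 148 can be replaced by 26.

Hence, for every $\varepsilon>0$, designs with $t\ge(1+\varepsilon)s$ have strength bounded in terms of $\varepsilon$ alone. With [BNS], the condition $t\ge2s-2$ forces $s\le132$. For sharp configurations we find the exact bound.

**Theorem 2.** A sharp configuration in $S^{d-1}$, $d\ge3$, has $s\le6$ and $t\le11$.

The minimal vectors of the Leech lattice attain both bounds.

**Theorem 3.** There is no $m$-stiff configuration in $S^{d-1}$ with $d\ge3$ and $m\ge6$.

With [BKN, §5], it follows that an $m$-stiff configuration exists exactly in these cases: $m\le3$; $m=4$ and $6(d+1)(d+2)$ is a square; $m=5$ and $10(d+1)(d+4)$ is a square. In Theorem 3, the cases $6\le m\le10$ are quoted from [BKN, Theorem 6.1]. This is the only computer-assisted input to the paper.

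Theorem 1 rests on the next result. We write $(a)_j=a(a+1)\cdots(a+j-1)$.

**Theorem 4.** Let $K/\mathbb Q_p$ be a finite extension with ramification index $e$ and residue field of order $q$. Let $A,B$ be positive rationals lying in $\mathbb Z_p$, and let $2n\ge p$. If $z_i,w_i\in K$ satisfy
$$\sum_{i=1}^n w_iz_i^j=\frac{(A)_j}{(A+B)_j}\qquad(0\le j\le t),$$
then $t\le n-1+(8q+2)\,e\lfloor\log_p2n\rfloor$.

The right-hand sides are the moments of the normalized Jacobi weight $z^{A-1}(1-z)^{B-1}$ on $[0,1]$. Any $n$ distinct nodes give a formula of degree $n-1$. So for each such weight, the largest degree attainable with $n$ rational nodes is $n+O(\log n)$, against $2n-1$ for real nodes. This solves [M, Problem 1.1] asymptotically for these weights. Earlier nonexistence results, such as those of Sawa and Uchida [SU], concern $t\ge2n-2$.

I do not know whether the logarithmic terms are necessary. The classification of sharp configurations with $s\le6$ remains open.

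**Methods.** Section 2 proves a $p$-adic Rolle theorem. The division into discs and annuli is inspired by uniform Chabauty bounds [St]. Section 3 develops the Galois action on idempotents used in [BNS]. Sections 4–6 read Stieltjes' electrostatic relations [Sz, §6.7] over $\mathbb Q_2$ and combine them with Newton polygons, which were used for tight designs in [BD].

## 2. Quadrature with $p$-adic nodes

Normalize the valuation of $\mathbb C_p$ by $v(K^\times)=\mathbb Z$, and write $|y|=\rho^{v(y)}$ with $0<\rho<1$. Put $L=e\lfloor\log_p2n\rfloor\ge1$, so that $v(k)\le L$ for $k=1,\dots,2n$. Let $D$ be the open unit disc. For $a\in\mathbb Z_p$, the series $(1+y)^a$ converges and has no zeros on $D$.

For $a\in\mathbb Z_p$, call a function $\Psi$ on $D$ *$a$-admissible* if:

- it is the product of a nonzero rational function of degree at most $2n$ and a power series that converges without zeros on $D$;
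- each pole $y_i\in D\setminus\{0\}$ is double and lies in $K$, and $\Psi(y)y^{-a-1}dy$ has residue zero there.

Powers are defined locally by the binomial series, up to a constant factor. The residue condition says that the principal part of $\Psi$ at $y_i$ is that of
$$\Big(y\frac{d}{dy}-a\Big)\frac{c_iy_i}{y-y_i}\tag{1}$$
for some $c_i\ne0$.

Let $\nu^+(R)$ and $\nu^-(R)$ be the number of zeros minus the number of poles in $|y|\le R$ and in $|y|<R$, respectively, counted with multiplicity. If the circle $|y|=R$ has no zeros or poles, the dominant term of the Laurent expansion on it has index $\nu^+(R)$ [R, Ch. 6]. Call an integer $k$ *exceptional* if $v(k-a)>L$.

**Lemma 5.** Let $\Psi$ be $a$-admissible, and let $R_1<R_2\le1$ belong to $|K^\times|$. Suppose that $R_1<|y|<R_2$ contains exactly $m\ge1$ distinct poles. Put $k_1=\nu^+(R_1)$ and $k_2=\nu^-(R_2)$. Then any $m$ consecutive integers $k$ with $k_2+L<k<k_1-L$ include an exceptional one.

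*Proof.* We may assume that such integers exist. Put $r_1=R_1/\rho$ and $r_2=\rho R_2$. The poles $y_1,\dots,y_m$ lie in $K$, so $r_1\le|y_i|\le r_2$. Expand $\Psi=\sum b_ky^k$ on $R_1<|y|<r_1$ and $\Psi=\sum b'_ky^k$ on $r_2<|y|<R_2$. Subtracting the functions (1) from $\Psi$ leaves a function analytic on the whole annulus. Therefore
$$b'_k-b_k=(k-a)u_k,\qquad u_k=\sum_{i=1}^m c_iy_i^{-k}.$$
Letting the radius tend to $R_1$ and to $R_2$ gives
$$|b_k|\le W_1(k):=|b_{k_1}|R_1^{k_1-k},\qquad |b'_k|\le W_2(k):=|b'_{k_2}|R_2^{k_2-k}.$$
The ratio $W_1/W_2$ increases strictly with $k$.

Let $k_2<k<k_1$. If $W_1(k)\ge W_2(k)$, then $|b_{k_1}|>|b'_{k_1}|$, so $0<|b_{k_1}|\le|u_{k_1}|$. Likewise, $W_2(k)\ge W_1(k)$ implies $0<|b'_{k_2}|\le|u_{k_2}|$. In both cases
$$|(k-a)u_k|\le\rho^{\min(k_1-k,\,k-k_2)}V(k),$$
where
$$V(k)=\max\big(|u_{k_1}|r_1^{k_1-k},\ |u_{k_2}|r_2^{k_2-k}\big)>0.$$

If the lemma fails, then $|u_k|<V(k)$ for $m$ consecutive values of $k$. Extend them to a maximal run $i<k<j$ with this property, where $k_2\le i<j\le k_1$. Then $\ell=j-i>m$. By maximality, $|u_i|r_2^i\ge|u_{k_2}|r_2^{k_2}$ and $|u_j|r_1^j\ge|u_{k_1}|r_1^{k_1}$. Hence
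$$|u_k|<\max\big(|u_j|r_1^{j-k},\ |u_i|r_2^{i-k}\big)\qquad(i<k<j).\tag{2}$$

Choose further numbers $y_{m+1},\dots,y_\ell\in\mathbb C_p$ of absolute value $r_1$. Let $e_h$ be the elementary symmetric functions of $y_1,\dots,y_\ell$. Then
$$\sum_{h=0}^{\ell}(-1)^he_hu_{i+h}=0,\qquad |e_h|\le\min\big(r_2^h,\ |e_\ell|r_1^{h-\ell}\big).$$
By (2), every term with $0<h<\ell$ has absolute value less than $M=\max(|u_i|,|e_\ell u_j|)$. The residue field of $\mathbb C_p$ is infinite, so $y_\ell$ can be chosen to make $|u_i+(-1)^\ell e_\ell u_j|=M$. This is a contradiction. ∎

The annulus contains $k_2-k_1+2m$ zeros. So Lemma 5 gives the following statement, which is trivial for $m=0$.

> $(*)$ If no exceptional $k$ satisfies $k_2<k<k_1$, then the annulus contains at least $m-2L$ zeros.

**Lemma 6.** Let $\Psi$ be $a$-admissible, with $m$ distinct poles in $D\setminus\{0\}$.

(a) If $a=-1$ and $0$ is not a pole, then $\Psi$ has at least $m-2L$ zeros in $D$.

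(b) In general, $\Psi$ has at least $m-(2q+2)L$ zeros in $D\setminus\{0\}$.

*Proof.* Assume $m\ge1$. Choose $R_0\in|K^\times|$ so small that $0<|y|\le R_0$ contains no zeros or poles.

(a) Apply Lemma 5 to $R_0<|y|<1$. Here $k_1\ge0$. The integers $k$ with $k_2+L<k<-L$ satisfy $-2n\le k+1<0$, so none is exceptional. There are therefore fewer than $m$ of them, and $k_2\ge-m-2L$. The number of zeros in $D$ is $k_2+2m$.

(b) Any two values of $\nu^\pm$ differ by at most $2n$. So the interval they span contains at most one exceptional integer $k^*$. Unless $k^*$ exists and $\nu^-(1)<k^*<\nu^+(R_0)$, we are done by $(*)$.

In the remaining case, let $R\in(R_0,1)$ be least with $\nu^+(R)\le k^*$. Then $\nu^-(R)>k^*$. So the circle $|y|=R$ contains a pole, and $R\in|K^\times|$. Statement $(*)$ applies to both annuli $R_0<|y|<R$ and $R<|y|<1$.

The poles on the circle lie in $q-1$ disjoint discs $c(1+D)$, where we choose $c\in K$ not to be a pole. For each disc, $\Psi(c(1+y))(1+y)^{-a-1}$ is $(-1)$-admissible, so (a) applies. In each of these $q+1$ regions, the number of zeros is at least the number of distinct poles minus $2L$. ∎

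*Proof of Theorem 4.* Merge equal nodes and discard zero weights. Put
$$\psi(z)=\sum_iw_i\left(\frac{z_i(1-z_i)}{(z-z_i)^2}+\frac{A-(A+B)z_i}{z-z_i}\right).$$
The coefficient of $z^{-j-1}$ at infinity is
$$\sum_iw_i\big((j+A)z_i^j-(j+A+B)z_i^{j+1}\big),$$
which vanishes for $j<t$. So $\psi$ vanishes to order at least $t+1$ at infinity.

Let $n'$ be the number of nodes other than $0$ and $1$. These nodes are double poles, and a node at $0$ or $1$ is a simple pole. Thus $\psi$ is nonzero, has degree at most $n+n'$, and has at most $n+n'-t-1$ finite zeros.

At a double pole, the ratio of the residue to the leading coefficient is $A/z_i-B/(1-z_i)$. Hence
$$\omega=\psi(z)\,z^{-A}(1-z)^{-B}dz$$
has residue zero there.

Cover $\mathbb P^1(K)$ by its $q+1$ residue discs. At $0,1,\infty$ use the coordinates $y=z,\ 1-z,\ 1/z$. On each other disc use $y=z-c$, where $c\in K$ is not a node. Up to a constant, $\omega=\Psi(y)y^{-a-1}dy$, where $\Psi$ is $\psi$ times binomial series and is $a$-admissible. The values of $a$ are $A-1$, $B-1$ and $1-A-B$ on the first three discs, and $-1$ on the others.

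By Lemma 6, the number of finite zeros of $\psi$ is at least
$$n'-3(2q+2)L-2(q-2)L=n'-(8q+2)L.$$
Comparing the two counts proves the theorem. ∎

## 3. Rationality, and the proof of Theorem 1

Let $\mu$ be the probability measure on $[-1,1]$ proportional to $(1-x^2)^{(d-3)/2}dx$. Let $Q_l\in\mathbb Q[x]$ be its orthogonal (Gegenbauer) polynomials, with $Q_l(1)=1$. Then $\int Q_l^2d\mu=1/h_l$, where $h_l$ is the dimension of the space of spherical harmonics of degree $l$. For $d\ge3$, the sequence $h_l$ increases strictly, and Dougall's linearization formula [AAR, §6.8] gives $\int Q_j^2Q_2\,d\mu>0$ for $j\ge1$.

**Proposition 7.** If a $t$-design $X$ of degree $s$ has $t\ge s+22$ and $t\ge264$, then $\langle x,y\rangle^2\in\mathbb Q$ for all $x,y\in X$.

*Proof.* Let $E_l$ be the matrix indexed by $X$ with entries $h_lQ_l(\langle x,y\rangle)/|X|$. The addition formula and the design property give $E_kE_l=\delta_{kl}E_l$ for $k+l\le t$ [DGS].

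Let $\mathcal A$ be the space of complex matrices whose $(x,y)$ entry depends only on $\langle x,y\rangle$. By interpolation it is spanned by $E_0,\dots,E_s$. So $\mathcal AE_j\subset\mathbb CE_j$ for $j\le22$.

Let $\sigma$ be any automorphism of $\mathbb C$. Acting entrywise, it preserves $\mathcal A$, so $\mathcal AE_j^\sigma\subset\mathbb CE_j^\sigma$. Since $E_l$ is idempotent for $l\le t/2$,
$$E_lE_j^\sigma\in\{0,E_j^\sigma\}\qquad(j\le22,\ l\le t/2).\tag{3}$$

Fix $x\in X$. Put $u(y)=\langle x,y\rangle$, and put $w(y)=\sigma(u(y))$ for $y\in X$. Write $\mathbb E$ for the average over $X$. The functions on $X$ that depend only on $u$ form an algebra $\mathcal F$. It contains $w$ and has dimension at most $s+1\le t$.

*Claim. If $1\le j\le22$, $l\le t/6$ and $\mathbb E[Q_l(u)Q_j(w)]\ne0$, then $Q_j(w)=Q_j(u)$ on $X$.*

The hypothesis says that the $(x,x)$ entry of $E_lE_j^\sigma$ is nonzero. By (3), $E_lE_j^\sigma=E_j^\sigma$. So $Q_j(w)$ lies in the column space of $E_l$, and is the restriction of a complex spherical harmonic $\phi$ of degree $l$.

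Consider the monomials $u^a\phi^b$ with $0\le b\le2$ and $a+bl\le t/2$. There are $3(\lfloor t/2\rfloor+1)-3l>t$ of them, and their restrictions lie in $\mathcal F$. So some nontrivial combination $R(u,\phi)$ vanishes on $X$. The polynomial $|R(u,\phi)|^2$ has degree at most $t$, so $R(u,\phi)$ vanishes on the whole sphere.

For all but finitely many $c\in(-1,1)$, the polynomial $R(c,\cdot)$ is nonzero. Then $\phi$ takes finitely many values on the sphere $\{u=c\}$. That sphere is connected because $d\ge3$, so $\phi$ is constant on it. By continuity $\phi$ is zonal, and $\phi(x)=1$ gives $\phi=Q_l(u)$. Averaging squares over $X$ gives $1/h_j=1/h_l$, so $j=l$. This proves the claim.

Suppose that $\mathbb E[Q_l(u)Q_j(w)]=0$ for all $1\le j\le22$ and $0\le l\le t/6$. Then
$$\mathbb E[f(u)g(w)]=\int f\,d\mu\int g\,d\mu\qquad(\deg f\le t/6,\ \deg g\le22).$$
So the functions $Q_a(u)Q_b(w)$ with $0\le a\le t/12$ and $0\le b\le11$ have a nonsingular diagonal Gram matrix for the bilinear form $\mathbb E[fg]$. This gives more than $t$ independent elements of $\mathcal F$, which is impossible.

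By the claim, therefore, $Q_j(w)=Q_j(u)$ for some $1\le j\le22$. Then
$$\mathbb E[Q_j(u)^2Q_2(w)]=\sigma\big(\mathbb E[Q_j(u)^2Q_2(u)]\big)\ne0.$$
Expand $Q_j^2$ in the $Q_l$ with $l\le44\le t/6$. The claim now gives $Q_2(w)=Q_2(u)$, that is, $w^2=u^2$. So every $\langle x,y\rangle^2$ is fixed by all automorphisms of $\mathbb C$, and is rational. ∎

*Proof of Theorem 1.* Fix $x\in X$. The values of $(1+\langle x,y\rangle)/2$ for $y\in X$, weighted by their frequencies, satisfy the equations of Theorem 4 with $A=B=(d-1)/2$ and $n=s+1$. If they are rational, take $K=\mathbb Q_3$. This gives the constant 26.

In general, we may assume $t>s+148$. Since $t\le2s$, we then have $t>296$, and Proposition 7 applies. The nodes lie in a field generated by square roots of rationals. This field embeds in $K=\mathbb Q_3(\sqrt{-1},\sqrt3)$, for which $q=9$ and $e=2$. Theorem 4 gives the constant $74\cdot2=148$. ∎

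## 4. Equilibria over $\mathbb Q_2$

From now on $v$ is the 2-adic valuation, unless stated otherwise.

Place charges $q_P$ at finitely many points $P\in\mathbb Q_2\cup\{\infty\}$. Either all charges are integers, or exactly two lie in $\frac12+\mathbb Z$ and the rest are integers. Some finite points of charge 2, called *nodes*, are in equilibrium:
$$\sum_{P\ne y,\infty}\frac{q_P}{y-P}=0\qquad\text{for each node }y.\tag{4}$$
This condition is invariant under affine changes of coordinate.

Consider the circle $C_j=\{y\in\mathbb Q_2:v(y)=j\}$. It is *occupied* if it contains a node. For $P$ inside it, meaning $v(P)>j$, put $\eta_P=P/2^j$. For $P$ outside it, put $\eta_P=2^j/P$, with $\eta_\infty=0$. In both cases $\eta_P\in2\mathbb Z_2$. Let $N_j$ be the total charge inside. We call $C_j$:

- *free* if it carries no charges other than nodes, and the two nonintegral charges, if present, lie on the same side of it with values of $\eta$ congruent modulo 4;
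- *regular* if it is free and that congruence holds modulo 8;
- *balanced* if it is free and $\sum_{P\notin C_j}q_P\eta_P\equiv0\pmod4$.

If all charges are integers, every free circle is regular. It is then balanced exactly when $C_{j-1}\cup C_{j+1}$ carries an even number of odd charges.

**Lemma 8.** (a) An occupied free circle contains exactly one node if $N_j$ is even, and exactly two if $N_j$ is odd.

(b) In a range of consecutive regular circles with odd $N_j$, at most one is occupied. The same holds for a range of consecutive balanced circles with even $N_j$.

*Proof.* Rescale an occupied free circle to be $C_0$, and write $N=N_0$. Let $I_k$ and $O_k$ be the sums of $q_P\eta_P^k$ over the inside and the outside. Moving one nonintegral charge onto the other makes all charges integral. This changes $I_k$ and $O_k$ by elements of $2^k\mathbb Z_2$, and by elements of $2^{k+1}\mathbb Z_2$ if the circle is regular. In particular, $I_k,O_k\in2^k\mathbb Z_2$.

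For the nodes $y_i$ on the circle, (4) becomes
$$\sum_{h\ne i}\frac{2y_i}{y_i-y_h}+N+\sum_{k\ge1}\big(I_ky_i^{-k}-O_ky_i^k\big)=0.\tag{5}$$
If there is one node, then $N\equiv I_1+O_1\pmod4$. So $N$ is even, and $4\mid N$ if the circle is balanced.

If there are several nodes, choose $y_1,y_2$ with $g=v(y_1-y_2)\ge1$ maximal. The residue field has two elements, so every other node has $v(y_1-y_h)<g$. For $i=1$, the first sum in (5) therefore has valuation $1-g$. It follows that $g=1$, that there is no third node, and that $N$ is odd. This proves (a).

In the two-node case, $4\mid y_1+y_2$. Subtracting the two equations (5) gives $y_1+y_2\equiv2(I_1+O_1)\pmod8$. Adding them modulo 16 then gives
$$N+1\equiv(I_1+O_1)^2+I_2+O_2\pmod8.$$
For a regular circle, the right side can be computed with integral charges. It then equals $(\sum q_P\eta_P)^2+\sum q_P\eta_P^2$, which is divisible by 8. So $N\equiv-1\pmod8$.

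For successive occupied circles in a range, the values of $N_j$ differ by 4 in the odd case and by 2 in the even case. The two congruences prove (b). ∎

We also need an explicit form of the Gegenbauer polynomials. For $m=2n+\epsilon$ with $\epsilon\in\{0,1\}$, put
$$u_r(h)=\binom nr\prod_{i=0}^{r-1}\frac{h+2i}{2\epsilon+1+2i}.$$
By [Sz, §4.7], $Q_m$ is proportional to
$$G_m^{(d)}(x)=x^\epsilon\sum_{r=0}^n(-1)^ru_r(h)x^{2r},\qquad h=d+m+\epsilon-2.\tag{6}$$
Its derivative is proportional to $G_{m-1}^{(d+2)}$. Modulo 2, $G_m^{(d)}$ equals $x^\epsilon$ for even $d$ and $x^\epsilon(1+x)^{2n}$ for odd $d$.

## 5. Sharp configurations

Suppose that a sharp configuration has degree $s\ge7$. By [BNS], its inner products $\alpha_1,\dots,\alpha_s$ are rational.

Let $\mathcal P$ be the two-dimensional space of polynomials of degree at most $s$ that are orthogonal, for $(1-x)\,d\mu$, to all polynomials of degree at most $s-2$. The design property shows that $f=\prod(x-\alpha_i)$ lies in $\mathcal P$.

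We show that no member of $\mathcal P$ over $\mathbb Q_2$ has $s$ distinct roots in $\mathbb Q_2$. This condition is open by Hensel's lemma. So we may perturb $f$ to avoid any finite set of lines in $\mathcal P$.

### 5.1. The equilibrium

Put $z=(1\pm x)/2$, with either sign. The weight becomes $z^{c-1}(1-z)^{c'-1}$, where $c=(d\mp1)/2$ and $c'=d-c$. Put $b=s+d-2$ and
$$F(z)=\sum_{r=0}^s(-1)^r\binom sr\frac{(b)_r}{(c)_r}z^r.$$
Then $F$ and $zF'$ span $\mathcal P$. Indeed, for $j\le s-2$, the expression $\frac{(b)_r(c)_{r+j}}{(c)_r(d)_{r+j}}$ is a polynomial in $r$ of degree $s-2$. The $s$-th finite difference annihilates both it and its product with $r$.

We may therefore assume that $f=zF'+\lambda F$ with $\lambda\notin\{0,-1,\dots,-s,b\}$, that $f(0)f(1)\ne0$, and that
$$\xi=\frac{\lambda(\lambda-c+1)}{(\lambda+s)(\lambda-b)}\notin\{0,1\}.\tag{7}$$
The hypergeometric equation for $F$ gives
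$$z(1-z)f'=\big((b-s-\lambda)z+\lambda-c+1\big)f+(\lambda+s)(\lambda-b)(z-\xi)F.$$
So at each root $z_i$ of $f$ we have $z_i\ne\xi$, $F(z_i)\ne0$ and $F'(z_i)/F(z_i)=-\lambda/z_i$. Differentiating the identity at $z_i$ gives
$$\sum_{h\ne i}\frac2{z_i-z_h}+\frac c{z_i}+\frac{c'}{z_i-1}-\frac1{z_i-\xi}=0.\tag{8}$$
Thus the roots are nodes of an equilibrium with further charges $c,c',-1$ at $0,1,\xi$. By (8), changing the sign in the definition of $z$ replaces $(z,\xi,c)$ by $(1-z,1-\xi,c')$.

For $z=(1+x)/2$, the polynomial $F$ is proportional to $G=G_s^{(d)}(x)$. So $f$ is proportional to
$$(1+x)G'+\lambda G=\kappa(1+x)G_{s-1}^{(d+2)}+\lambda G_s^{(d)},\tag{9}$$
where $\kappa=1$ for odd $s$ and $\kappa=-sb$ for even $s$.

### 5.2. Even $d$

Take $z=(1+x)/2$ and work in the coordinate $x$. The nonintegral charges $(d\pm1)/2$ are at $\pm1$, and the charge $-1$ is at $\zeta=2\xi-1$.

Modulo 2, the polynomials $(1+x)G_{s-1}^{(d+2)}$ and $G_s^{(d)}$ reduce to $1+x$ and $x$ for odd $s$, and to $x+x^2$ and $1$ for even $s$. These reductions are independent, so at most two nodes lie in $\mathbb Z_2$.

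*Case $\zeta\in\mathbb Z_2$.* The circles $C_{-j}$ with $j\ge1$ are free and have odd inside charge. They are regular for $j\ge2$. By Lemma 8 they contain at most four nodes in total. So $s\le6$, a contradiction.

*Case $v(\zeta)=-\ell<0$.* By (7),
$$\zeta+1=\frac{\lambda(2\lambda-d+3)}{(\lambda+s)(\lambda-b)}.$$
If $s$ is odd, then $b$ is odd, and $v(\zeta)<0$ forces $\lambda$ to be a unit. If $s$ is even, then $b$ is even, and $v(\zeta)<0$ forces $\lambda\notin sb\mathbb Z_2$. In both cases a primitive multiple of (9) reduces to 1, so no node lies in $\mathbb Z_2$.

We count the remaining nodes with Lemma 8.

- The circles $C_{-j}$ with $j>\ell$ are regular with odd inside charge. They contain at most two nodes in total.
- The nodes on $C_{-\ell}$ lie on the circles $v(x-\zeta)=i$ with $i>-\ell$. These have odd inside charge. They are regular, since the values of $\eta$ at $x=\pm1$ differ by an element of valuation $i+1+2\ell\ge3$. So $C_{-\ell}$ contains at most two nodes.
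- The circles $C_{-j}$ with $1\le j<\ell$ are free with even inside charge. They are balanced for $2\le j\le\ell-2$. They contain at most three nodes in total, on distinct circles.

Hence $s=7$, and the valuations of the reciprocals of the nodes begin $1\le v_1<v_2<v_3<v_4$. The elementary symmetric functions of these reciprocals thus satisfy $v(e_2)=v_1+v_2\ge3$ and $v(e_4)\ge v(e_2)+7$.

But the even part of (9) is $G'=1-3hx^2+h(h+2)x^4-\cdots$, with $h=d+6$. So $e_2=-3h$ and $e_4=h(h+2)$. Then $8\mid h$ and $v(e_4)=v(e_2)+1$, a contradiction.

### 5.3. Odd $d$

Now all charges are integers, and $c,c'$ have opposite parity. The two basis polynomials in (9) reduce to $(1+x)^s$ and $x(1+x)^{s-1}$, in some order. So at least $s-1$ nodes have $z\in\mathbb Z_2$.

Work in the coordinate $z$, with either sign. Let $M$ be the number of nodes in $2\mathbb Z_2$. We prove:

(i) If $v(\xi)\le0$, then $M\le2$. If $v(\xi)=0$ and $c$ is even, then $M\le1$.

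(ii) If $v(\xi)>0$, then $M\le4$ for odd $c$, and $M\le3$ for even $c$.

The two values of $M$ for the two signs then add up to at most 5. This gives $s\le6$, a contradiction.

*Proof of (i).* The circles $C_j$ with $j\ge1$ are free, with $N_j\equiv c\pmod2$. If $c$ is even, they are balanced for $j\ge2$, and also for $j=1$ when $v(\xi)=0$. Apply Lemma 8.

*Proof of (ii).* Put $\ell=v(\xi)$. Lemma 8, applied to circles centred at $\xi$, shows that $C_\ell$ contains zero or two nodes. Of the two ranges $j>\ell$ and $1\le j<\ell$, one has odd inside charge. It contains either no nodes or a pair on one circle. The other has even inside charge, and its circles are balanced except for the one adjacent to $C_\ell$. It contains at most two nodes, on distinct circles; call them *single*.

Write $f=\sum(-1)^ra_rz^r$, and put $g_r=v(r+\lambda)$ and $\delta_r=v(a_r/a_{r+1})$. We have
$$\frac{a_r}{a_{r+1}}=\frac{(r+1)(r+c)(r+\lambda)}{(s-r)(b+r)(r+1+\lambda)}.$$
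Since $s+b$ is odd, $(s-r)(b+r)$ is even. So
$$\delta_r\le v(r+1)+v(r+c)-1+g_r-g_{r+1}.\tag{10}$$
Order the valuations of the nodes as $v_1\ge\dots\ge v_s$. The Newton polygon gives
$$\delta_r+\dots+\delta_{k-1}\ge v_{r+1}+\dots+v_k\qquad\text{if }r<k\text{ and }v_k>v_{k+1}.\tag{11}$$
If (ii) fails, one of the following three cases occurs.

*Case 1: $c$ is odd and $M\ge5$.* Both pairs and a single node are present, so $v_1=v_2>v_3=v_4>v_5>v_6$ with $v_5\ge1$. The innermost pair forces $c\equiv-1\pmod8$, by the proof of Lemma 8. By (10) and (11), $1\le\delta_4\le g_4-g_5-1$. Hence $g_4\ge2$ and $g_2=1$. Then $\delta_2+\delta_3\le1+g_2-g_4\le0$, contradicting (11).

*Case 2: $c$ is even, $M\ge4$, and there are zero or two single nodes.* Then $v_2>v_3=v_4>v_5$ with $v_4\ge1$. From $2\le\delta_1\le g_1-g_2$ we see that $\lambda$ is a unit, so $g_0=g_2=g_4=0$. Now
$$4\le\delta_0+\delta_1\le v(c)-1,\qquad 2\le\delta_2+\delta_3\le v(c+2).$$
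These inequalities are incompatible.

*Case 3: $c$ is even, $M=5$, and there is one single node.* Then $v_1>v_2=v_3>v_4=v_5>v_6$ with $v_5\ge1$. If $\lambda$ is a unit, then
$$0<\delta_0\le v(c)-2,\qquad 0<\delta_2\le v(c+2)-2,$$
which is impossible. Otherwise $g_1=g_3=g_5$, and
$$4\le\delta_1+\delta_2\le v(c+2)-1,\qquad 2\le\delta_3+\delta_4\le v(c+4),$$
which is again impossible. This proves (ii).

So $s\le6$ in every dimension $d\ge3$. Since $t\le2s$, and $t=2s$ is impossible for $s\ge3$ [DGS, BD], we get $t\le11$. This proves Theorem 2. ∎

## 6. Stiff configurations

Suppose that an $m$-stiff configuration exists, with $m=2n+\epsilon\ge6$. By [BKN, Lemma 2.1 and §3], which build on a criterion of Borodachov, the square of every zero of $Q_m$ is rational. By (6), the polynomial
$$S_h(Y)=\sum_{r=0}^n(-1)^ru_r(h)Y^{n-r}$$
has $n$ distinct rational roots, none equal to $0$ or $1$.

Pfaff's transformation gives $S_h(Y)=(-1)^nS_{h^*}(1-Y)$, where $h^*=2\epsilon+1-h$. So $S_{h^*}$ has the same property, and we may interchange $h$ and $h^*$. With $\beta=h/2$ and $\gamma=\epsilon+\frac12$, the polynomial $S=S_h$ satisfies
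$$Y(1-Y)S''+\big(1-n-\beta+(2n+\gamma-2)Y\big)S'-n(n+\gamma-1)S=0.\tag{12}$$

**Step 1: $m\le11$.** We may assume that $h$ is even. Then $v(u_1)\ge1$, and $v(u_r)\ge r+1$ for $r\ge2$. So $2^{-n}S(2Y)\equiv Y^{n-1}(Y-u_1/2)\pmod2$. All roots lie in $2\mathbb Z_2$, and at most one lies on $C_1$.

By (12), the roots are nodes of an equilibrium with the integral charge $1-n-\beta$ at $0$ and a nonintegral charge at $1$. Add a charge $\frac12$ at $\infty$, which does not affect (4). Then $C_2$ is free, and every $C_j$ with $j\ge3$ is regular and balanced. Lemma 8 gives $n\le1+2+2=5$.

**Step 2: $m\ne11$.** Now let $v$ be the 3-adic valuation. Let $Y_0\in\mathbb Z_3$ be a root of $S$, and put $\tau=Y_0(1-Y_0)$. Repeated differentiation of (12) shows that $\tau^{j-1}S^{(j)}(Y_0)/S'(Y_0)\in\mathbb Z_3$ for all $j\geq1$. Since $v(j!)<j-1$ for $j\ge2$, Taylor's formula shows that $Y_0$ is the only root in $Y_0+3\tau\mathbb Z_3$. Hence, for both $S_h$ and $S_{h^*}$:

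> $(**)$ At most one root is congruent to $-1$ modulo 3, and at most two roots have any given positive valuation.

For $m=11$ we have $n=5$ and $h^*=3-h$. Write $U(h)=(v(u_1),\dots,v(u_5))$.

*Suppose that $3\mid h$.* We may assume $h\not\equiv3\pmod9$. With $k=v(h)$,
$$U(h)=(k-1,\ k-1,\ k-1,\ k-2,\ k-2).$$
If $k=1$, the Newton polygon has the nonintegral slope $-1/4$. If $k\ge3$, all five roots have the same positive valuation, contradicting $(**)$. If $k=2$, all roots are units, and $5\equiv\sum Y_i^2=u_1^2-2u_2\equiv0\pmod3$, which is false.

*Suppose that $3\nmid h$.* We may assume $h\equiv1\pmod3$. Put $k=v(h+2)$, $k'=v(h+8)$ and $k^*=v(h-7)$. Then
$$U(h)=(-1,\ k-1,\ k-1,\ k-3,\ k+k'-3),$$
$$U(h^*)=(-1,\ -1,\ k^*-1,\ k^*-3,\ k^*-3).$$
If $k=1$, the Newton polygon of $S_h$ has the nonintegral slope $-1/3$. So $k\ge2$, $k'=1$ and $k^*\ge2$. If $k\ge3$ or $k^*\ge3$, the corresponding polygon has an edge of positive slope and length at least three, contradicting $(**)$.

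So $k=k^*=2$, and $3S_h(Y)\equiv\pm Y(Y-\theta)^3\pmod3$ with $\theta=\pm1$. Since $3S_h(1)=3u_5(h^*)$ is a unit, $\theta=-1$. Three roots are then congruent to $-1$, contradicting $(**)$.

This excludes every $m\ge11$. The cases $6\le m\le10$ are [BKN, Theorem 6.1], so Theorem 3 follows. ∎
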